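\documentclass[centertags,leqno,a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\phi{\varphi}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\bA{\overline{\mathcal{A}}}
\def\RP{\mathbb{R}\mathrm{P}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\dlQ}{Q}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Coactions and spherical classes]
{Coactions, Dickson invariants and the conjectures on spherical classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
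Curtis' conjecture says that in positive degrees the mod~$2$ Hurewicz
homomorphism of $Q_0S^0$ sees only the Hopf and Kervaire invariants.
Its algebraic counterpart, due to Hung, says that the Lannes-Zarati
homomorphism is zero in positive stems in every homological degree
greater than~$2$. Both lead to questions about the Steenrod action on
Dyer-Lashof words of arbitrary length.

We prove both conjectures. We replace the Nishida
relations by a multiplicative coaction expressed through additive power
series. This yields a vanishing theorem in $\Tor_1$ over the Steenrod
algebra for ideals in Dickson algebras, which we apply to Singer's
complex by means of a transfer, and to $QS^k$ by means of a secondary
operation.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The subject of this paper is the mod~$2$ Hurewicz homomorphism
\[
h\colon\pi_d^s=\pi_d(Q_0S^0)\to H_d(Q_0S^0)\qquad(d>0).
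\]
Curtis~\cite{Curtis} asserted that it is non-zero only on elements of
Hopf or Kervaire invariant one. Wellington~\cite{Wellington} found a gap
in the argument, and the assertion became known as Curtis' conjecture;
see~\cite{Kuhn:Hurewicz,Zare} for later work. Lannes and
Zarati~\cite{LZ} constructed homomorphisms
\[
\phi_s\colon\Ext_{\A}^{s,s+d}(\F_2,\F_2)\to
\bigl((\F_2\otimes_{\A}D_s)^d\bigr)^*,
\]
where $D_s$ is the Dickson algebra, which form an associated graded
version of~$h$. Hung~\cite{Hung:Transfer} conjectured that $\phi_s=0$
whenever $s>2$ and $d>0$. This was verified for $s=3,4,5$
in~\cite{Hung:Transfer,Hung:Triviality,HQT}, on decomposable elements by
Hung \& Peterson~\cite{HungPeterson}, and on the image of Singer's
transfer by Hung \& Nam~\cite{HungNam}. Because of differentials and
jumps in filtration, neither conjecture is a formal consequence of the
other.

We prove Hung's conjecture for all~$s$ in Theorem~\ref{thm:LZ}. We prove
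Curtis' conjecture in Theorem~\ref{thm:Curtis}, together with the
statement that for $k\geq1$ the Hurewicz homomorphism of $QS^k$ sees only
the Hopf invariant in positive stems, which is the case of spheres in a
conjecture of Eccles. We also show that the extension of Hung's
conjecture to all unstable modules~\cite{HungTuan} is false. The account
above reflects the literature known to us, and we cannot exclude overlap
with very recent independent work.

Our use of coactions is in the spirit of Baker~\cite{Baker}. His point is that the
interaction of power operations with Steenrod operations becomes
manageable when it is written as a coaction, which is multiplicative and
is given by substitution into an additive power series; working modulo
squares then isolates the Milnor primitives~\cite[sections~4 and~7]{Baker}.
We work with the duals of the spaces of Dyer-Lashof words, which are
ideals in Dickson algebras. In Part~\ref{part:1} we show that a word
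annihilated by the Steenrod algebra must pair non-trivially with an
invariant that is highly divisible by the top Dickson class, and that the
relevant instability relation on such an invariant is decomposable.
Parts~\ref{part:2} and~\ref{part:3} deduce the two conjectures and can be
read independently of each other.

\subsection*{Notation, etc}
Coefficients are in $\F_2$ unless otherwise indicated, and $\nu$ is the
$2$-adic valuation. The Steenrod algebra is~$\A$, its augmentation ideal
is $\bA$, and $\Tor_t(K)$ means $\Tor_t^{\A}(\F_2,K)$, calculated with
the bar complex. An \emph{annihilated functional of degree~$n$} on an
$\A$-module~$K$ is a linear map $K^n\to\F_2$ which vanishes on
$(\bA K)^n$. We use the same adjective for homology classes.

If $v\in K$ and $\Sq^av=0$ with $a>0$, there is a class
$[\Sq^a]v\in\Tor_1(K)$. For a presentation $K=F/B$ with $F$ free, the
connecting homomorphism $\Tor_1(K)\to B/\bA B$ is injective. So if
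$\tilde v\in F$ lifts~$v$, then
\[
[\Sq^a]v=0\quad\Longleftrightarrow\quad\Sq^a\tilde v\in\bA B.
\]

\part{Coactions on Dickson algebras}\label{part:1}

\section{Dickson invariants and Milnor primitives}\label{sec:Dickson}

Let $V$ be an $\F_2$-vector space with basis $x_1,\ldots,x_r$ in
degree~$1$, where $r\geq1$, and let $S(V)$ be its symmetric algebra. The
polynomial
\[
f_V(T)=\prod_{x\in V}(T+x)=\sum_{i=0}^rq_iT^{2^i}
\]
is additive, with $q_r=1$ and $|q_i|=2^r-2^i$. The Dickson algebra is
\[
D_r=S(V)^{\GL(V)}=\F_2[q_0,\ldots,q_{r-1}].
\]
We write $q_i(V)$ when the space needs to be named. Since $q_0$ is the
product of the non-zero elements of~$V$, each ideal $q_0^kD_r$ is an
$\A$-submodule. If $U\subseteq V$ has dimension~$t$, then $f_V$ reduces
to $f_{V/U}^{2^t}$ modulo~$U$. Hence reduction modulo~$U$ maps $D_r$ onto
the $2^t$-th powers in $D_{r-t}$, with kernel $(q_0,\ldots,q_{t-1})$.

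The coaction of the dual Steenrod algebra on $S(V)$ is the ring
homomorphism sending $x\in V$ to $\xi(x)=\sum_i\xi_ix^{2^i}$. For
$i\geq1$ the coefficient of $\xi_i$ is a Milnor primitive $\delta_i\in\bA$,
which acts as the derivation with $\delta_ix=x^{2^i}$. In particular
$\delta_1=\Sq^1$. The following formulae are well known.

\begin{lem}\label{lem:Milnor}
On $D_r$ we have $\delta_i=q_0\,\partial/\partial q_i$ for $1\leq i<r$,
while $\delta_rq_l=q_0q_l$ for $0\leq l<r$.
\end{lem}
\begin{proof}
Applying $\delta_i$ to $f_V(x)=0$ shows that
\[
q_0T^{2^i}+\sum_{l<r}(\delta_iq_l)T^{2^l}
\]
vanishes on~$V$. So this polynomial is zero if $i<r$, and is $q_0f_V(T)$
if $i=r$.
\end{proof}

If $v\in q_0D_r$, then $v^2$ is $\Sq^1(q_1v^2/q_0)$ when $r\geq2$, and
$\Sq^1(v^2/q_0)$ when $r=1$. Thus
\begin{equation}\label{eq:squares}
v\in q_0D_r\quad\Longrightarrow\quad v^2\in\Sq^1(q_0D_r).
\end{equation}

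Set
\[
\omega=q_0^{2-r}q_1\cdots q_{r-1}\in D_r[q_0^{-1}],
\]
which has degree~$r$. Call a monomial
$q^e=q_0^{e_0}\cdots q_{r-1}^{e_{r-1}}$ in $D_r[q_0^{-1}]$ \emph{special}
if it has the form $\omega X^2$, i.e., if $e_0\equiv r\pmod2$ and the
other exponents are odd.

On the fraction field of $S(V)$ let $C$ be the additive operator with
$C(g^2x_1\cdots x_r)=g$ and $C(g^2\prod_{i\in I}x_i)=0$ for each proper
subset $I\subset\{1,\ldots,r\}$. On $S(V)$ this is Kameko's
map~\cite{Kameko}, and a check on monomials shows that
\begin{equation}\label{eq:Kameko}
C\Sq^{2i}=\Sq^iC.
\end{equation}
The associated squaring operation for Dickson algebras was studied by
Hung~\cite{Hung:Transfer}.

\begin{lem}\label{lem:Cartier}
A monomial $q^e$ which is not special is the image under some $\delta_i$
of a monomial in which $q_0$ has exponent $e_0-1$, and $C(q^e)=0$. On
special monomials, $C(\omega X^2)=X$.
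\end{lem}
\begin{proof}
If $e_i$ is even for some $i\geq1$, then $q^e=\delta_i(q^eq_i/q_0)$.
Otherwise $e_0\not\equiv r\pmod 2$, so the exponents of $q^e/q_0$ have
odd sum and $q^e=\delta_r(q^e/q_0)$. Also $C\delta_i=0$, because
$\delta_ig=\sum_l\partial(x_l^{2^i}g)/\partial x_l$.

It remains to show that $C(\omega)=1$. Write
$dx=dx_1\wedge\cdots\wedge dx_r$ and $dq=dq_0\wedge\cdots\wedge dq_{r-1}$.
We have $\det(\delta_ix_l)=q_0^2$, and $\det(\delta_iq_l)=q_0^{r+1}$ by
Lemma~\ref{lem:Milnor}, so $dq=q_0^{r-1}dx$. The map
$g\,dx\mapsto C(g)\,dx$ is the Cartier operator, which is given by the
same rule in any system of \'etale coordinates~\cite[theorem~7.2]{Katz}.
Using the coordinates $q_i$, we find that it sends
\[
\omega\,dx=(q_0^{1-r})^2\,q_0q_1\cdots q_{r-1}\,dq
\]
to $q_0^{1-r}dq=dx$.
\end{proof}

\begin{prop}\label{prop:Descent}
Let $k\geq0$, let $y$ be a non-zero annihilated functional of degree~$n$
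on $q_0^kD_r$, and put $N=2^{\nu(n+k+1)}$. Then $y$ is non-zero on
$q_0^{k+N-1}D_r$.
\end{prop}
\begin{proof}
We use induction on~$N$, the case $N=1$ being trivial. Suppose that
$N\geq2$, so $n+k$ is odd. As $q_0$ is the only generator of odd degree,
each monomial of degree~$n$ in $q_0^kD_r$ has $e_0\equiv n\pmod 2$, and
therefore $e_0\geq k+1$. By Lemma~\ref{lem:Cartier}, $y$ vanishes on those
which are not special. Since $y\neq0$, it follows that $n\equiv r\pmod2$.
Put
\[
k'=(k+r-1)/2,\qquad n'=(n-r)/2.
\]
For $X\in q_0^{k'}D_r$ we have $\omega X^2\in q_0^{k+1}D_r$, so
$y'(X)=y(\omega X^2)$ defines a functional of degree~$n'$ on
$q_0^{k'}D_r$, and $y=y'C$. In particular $y'\neq0$. It is annihilated,
since for $i>0$ equation~\eqref{eq:Kameko} gives
\[
y'(\Sq^iX)=y'C\bigl(\Sq^{2i}(\omega X^2)\bigr)
          =y\bigl(\Sq^{2i}(\omega X^2)\bigr)=0.
\]
Now $n'+k'+1=(n+k+1)/2$, so by induction $y'(X)=1$ for some $X$ divisible
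by $q_0^{k'+N/2-1}$. Then $y(\omega X^2)=1$, and $\omega X^2$ is divisible
by $q_0^{k+N-1}$.
\end{proof}

The same argument recovers the known answer in rank~$2$.

\begin{lem}\label{lem:Rank2}
A non-zero annihilated functional on $D_2$ is the coefficient of
$q_1^{2^j-1}$ in the monomial basis, for some $j\geq0$.
\end{lem}
\begin{proof}
This is clear in degree~$0$. In positive degree, a monomial which is not
special is either divisible by~$q_0$ or is a square, so lies in $\bA D_2$.
As above, $y=y'C$ where $y'(X)=y(q_1X^2)$ is annihilated, and we use
induction on the degree.
\end{proof}

\section{Decomposing instability relations}\label{sec:Relations}

Let $P=x\F_2[x]=\widetilde H^*(\RP^\infty)$.

\begin{lem}\label{lem:xN}
Let $g$ be an element of an unstable module~$M$, let $a>0$, and put
$N=2^{\nu(a)}$. If $a>N+|g|$, then
\[
[\Sq^a](x^N\otimes g)=0\in\Tor_1(P\otimes M).
\]
\end{lem}
\begin{proof}
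By naturality we may assume that $M=F/B$, where $F$ is free on a lift
$\iota$ of~$g$. The module $P\otimes F$ is free, so we have to show that
$\Sq^a(x^N\otimes\iota)\equiv0$, where $\equiv$ denotes congruence modulo
$\bA(P\otimes B)$. Note that $\Sq^bz\in B$ whenever $z\in F$ and $b>|z|$.

We first show that
\begin{equation}\label{eq:claim}
x^e\otimes\Sq^bz\equiv0
\qquad\text{if $e>0$, $b>|z|$ and $\nu(e)>\nu(b)$},
\end{equation}
by induction on $L=2^{\nu(b)}$. As $e-L$ is a positive odd multiple
of~$L$, the Cartan formula and the Adem relations give
\[
\Sq^L(x^{e-L}\otimes\Sq^bz)
=x^e\otimes\Sq^bz+
\sum_{0\leq l\leq L/2}\binom{b-l-1}{L-2l}
x^{e-L}\otimes\Sq^{b+L-l}\Sq^lz.
\]
The left hand side is congruent to~$0$. The coefficient for $l=0$ is even
because $b-1\equiv L-1\pmod{2L}$. For $l>0$ we have $b+L-l>|z|+l$ and
$\nu(b+L-l)=\nu(l)<\nu(e-L)$, so the inductive hypothesis applies. This
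proves~\eqref{eq:claim}.

Now take $b=a-N$, which exceeds $|\iota|$ and is divisible by~$2N$. Then
$\binom{b-1}{N}$ is odd, so
\[
\Sq^N(x^N\otimes\Sq^b\iota)
=x^{2N}\otimes\Sq^b\iota+x^N\otimes\Sq^a\iota
+\sum_{0<l\leq N/2}\binom{b-l-1}{N-2l}x^N\otimes\Sq^{a-l}\Sq^l\iota.
\]
The left hand side is congruent to~$0$, and by~\eqref{eq:claim} so is the
last sum. The two remaining terms add up to $\Sq^a(x^N\otimes\iota)$.
\end{proof}

To exploit this we express Dickson invariants as traces. Let $r\geq2$,
put $x=x_r$ and $W=\langle x_1,\ldots,x_{r-1}\rangle$, and let
$M=D_{r-1}[x]$ be the ring of invariants of the stabiliser of the pair
$(W,x)$. The relative trace $\tr\colon M\to D_r$ is $\A$-linear and
$D_r$-linear. It is a sum over all pairs $(W',x')$ consisting of a
hyperplane of~$V$ and a vector outside it.

\begin{lem}\label{lem:Trace}
The image of\/ $\tr$ lies in $q_0D_r$, and there is an element
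$\epsilon\in x^2M$ with $\tr\epsilon=q_0$.
\end{lem}
\begin{proof}
Reduce the sum defining $\tr g$ modulo a non-zero $u\in V$. When $u\in W'$,
the terms for $(W',x')$ and $(W',x'+u)$ cancel. There are $2^{r-1}$
hyperplanes not containing~$u$, and they all make the same contribution.So every such $u$ divides $\tr g$.

The polynomial $f_W(T)+f_W(x)$ has set of roots $x+W$ and constant
derivative $q_0(W)$. Lagrange interpolation therefore gives
$\sum_{x'\in x+W}(x')^{2^{r-1}-1}=q_0(W)$. Also $q_0(W)f_W(x)=q_0$. So
for $\epsilon=x^{2^{r-1}-1}f_W(x)$, each of the $2^r-1$ hyperplanes
contributes $q_0$ to $\tr\epsilon$.
\end{proof}

Here is the result on which both applications rest. It is similar in
spirit to the theorem of Hung \& Nam~\cite{HungNam} that, in rank greater
than~$2$, Dickson invariants of positive degree become
$\A$-decomposable in $S(V)$.

\begin{thm}\label{thm:Key}
Let $r\geq2$ and $k\geq0$, and let $y$ be a non-zero annihilated
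functional of degree~$n$ on $q_0^kD_r$, where $n+k$ is odd. Then there is
an element $v\in q_0^{k+1}D_r$ for which $y(v)=1$ and
\[
[\Sq^{n+k+1}]v=0\in\Tor_1(q_0^{k+1}D_r).
\]
\end{thm}
\begin{proof}
Here $N=2^{\nu(n+k+1)}\geq2$. By Proposition~\ref{prop:Descent} we can
choose $v\in q_0^{k+N-1}D_r$ with $y(v)=1$. Since $x$ divides $q_0$
in~$M$, we have $\epsilon v/q_0=x^Ng$ for some $g\in q_0^kM$. By
Lemma~\ref{lem:Trace} there is an $\A$-linear map
\[
P\otimes q_0^kM\to q_0^{k+1}D_r;\quad x^e\otimes g'\mapsto\tr(x^eg'),
\]
and it takes $x^N\otimes g$ to~$v$. Now apply Lemma~\ref{lem:xN}.
\end{proof}

We remark that this fails for $r=1$, $k=0$ and $n=2^j-1$, which is where
the Kervaire invariant appears.

\part{The Lannes-Zarati homomorphism}\label{part:2}

\section{Singer's complex and a transfer}\label{sec:Singer}

We recall the following from Singer~\cite{Singer}. Put
$V_i=\langle x_1,\ldots,x_i\rangle$. For any space $W$ of linear forms let
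\[
g_W(T)=f_W(T)/q_0(W)=T+\cdots,
\]
and set $\tau_i=g_{V_{i-1}}(x_i)$. Elements of $D_t[q_0^{-1}]$ are Laurent
polynomials in $\tau_1,\ldots,\tau_t$; for example,
$q_0=\tau_1^{2^{t-1}}\cdots\tau_{t-1}^2\tau_t$. Let $\Gamma_t$ be spanned
by the homogeneous $F\in D_t[q_0^{-1}]$ for which $q_0^{|F|}F\in D_t$, and
let $\Gamma_0=\F_2$. (Singer writes $\Gamma_t^+$.) For an $\A$-module~$K$,
the formula
\[
\partial(\tau_1^{j_1}\cdots\tau_t^{j_t}\otimes v)
=\tau_1^{j_1}\cdots\tau_{t-1}^{j_{t-1}}\otimes\Sq^{j_t+1}v
\]
makes $\Gamma_*\otimes K$ a complex with homology $\Tor_*(K)$. The
isomorphism is induced by the map to the bar complex
\begin{equation}\label{eq:Bar}
\tau_1^{j_1}\cdots\tau_t^{j_t}\otimes v\mapsto
[\Sq^{j_1+1}|\cdots|\Sq^{j_t+1}]v,
\end{equation}
where $\Sq^i=0$ for $i<0$.

When $K=\F_2$, the elements of $D_s\subseteq\Gamma_s$ are cycles. By a
theorem of Hung~\cite[section~3]{Hung:Transfer}, the dual of $\phi_s$
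sends an element of $D_s$ to its homology class in $\Tor_s(\F_2)$.

Now let $V$ have dimension $t+r$, and let $W\subseteq V$ have
dimension~$t$. The additive polynomials $f_W$ and $g_W$ are defined
on~$V/W$. For $v\in D_r$ we write $v(f_W)$ and $v(g_W)$ for the results of
evaluating $v$ on the images of a basis of $V/W$. These do not depend on
the basis. Define
\[
J\colon\Gamma_t\otimes D_r\to\Gamma_{t+r};\quad
J(F\otimes v)=\sum_{\dim W=t}F(W)\,v(g_W).
\]
The sum is $\GL(V)$-invariant of degree $|F|+|v|$, and its poles have at
most this order, so it does lie in $\Gamma_{t+r}$. We view $J$ as an
algebraic James-Hopf invariant, compare~\cite{Kuhn:JH}.

\begin{prop}\label{prop:J}
The map $J$ commutes with the differentials.
\end{prop}
\begin{proof}
For $t=0$ this says that elements of $D_r$ are cycles, so assume
$t\geq1$. Write $u=x_{t+r}$ and $V'=V_{t+r-1}$, and regard rational
functions as Laurent series in~$u$. For any $W'\subseteq V'$, the element
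$g_{W'}(u)$ is a local parameter with derivative~$1$, so the coefficient
of its inverse in any Laurent series equals the coefficient of $u^{-1}$.
Taking $W'=V'$, we see that $\partial$ on $\Gamma_{t+r}$ is the residue at
$u=0$.

The terms of $J(F\otimes v)$ with $u\notin W$ are regular at $u=0$. The
other subspaces have the form $W=W'\oplus\langle u\rangle$ with
$W'\subseteq V'$. Put $\tau=g_{W'}(u)$. Comparison of roots and linear
terms shows that
\[
g_W(T)=g_{W'}(T)+\tau^{-1}g_{W'}(T)^2.
\]
Substitution of $T+\tau^{-1}T^2$ is a specialisation of the coaction,
hence
\[
v(g_W)=\sum_i\tau^{-i}(\Sq^iv)(g_{W'}).
\]
If $F=\sum_jF_j\tau_t^j$, then $F(W)=\sum_jF_j(W')\tau^j$, so the term
indexed by~$W$ has residue $\sum_jF_j(W')(\Sq^{j+1}v)(g_{W'})$. Summing
over $W'$ gives $J\partial(F\otimes v)$.
\end{proof}

In particular $\Sq^iv=\partial J(\tau_1^{i-1}\otimes v)$ for $i>0$, so
$\bA D_r$ consists of boundaries.

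\begin{lem}\label{lem:Reduction}
If $U\subseteq V$ has dimension~$t$ and $v\in D_r$, then the Dickson
invariant $\sum_{\dim W=t}v(f_W)$ reduces to $v^{2^t}$ modulo~$U$.
\end{lem}
\begin{proof}
The $2$-group $1+\Hom(V/U,U)\leq\GL(V)$ permutes the terms and acts
trivially modulo~$U$. The only $t$-dimensional subspace it preserves
is~$U$, and $f_U(T)$ reduces to $T^{2^t}$.
\end{proof}

\section{Vanishing of the Lannes-Zarati homomorphism}\label{sec:LZ}

We need one calculation to cover a parity excluded from
Theorem~\ref{thm:Key}. Write $\beta=\Sq^1$.

\begin{lem}\label{lem:Tower}
Let $v$ have degree $n>0$ in an unstable module~$K$, and let $t\geq1$ be
such that $2^{t-1}n$ is even. Then the cycle
$q_0^n\otimes v\in\Gamma_t\otimes K$ represents
$[\beta|\cdots|\beta]v_t\in\Tor_t(K)$, where $v_0=v$ and
$v_{i+1}=\Sq^{2^in}v_i$.
\end{lem}
\begin{proof}
Put $a_i=\Sq^{2^in}$ and $b_i=\Sq^{2^in+1}$. Then $b_iv_i=0$, and the Adem
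relations give
\[
b_{i+1}b_i=0,\quad a_{i+1}b_i=b_{i+1}a_i,\quad
\beta a_{t-1}=b_{t-1},\quad\beta b_{t-1}=0.
\]
Let $\beta^{(i)}$ stand for a string of $i$ entries~$\beta$, and define
bar chains
\begin{align*}
z_i&=[\beta^{(i)}|b_{t-1}|\cdots|b_i]v_i&&(0\leq i\leq t),\\
w_i&=\sum_{l=i}^{t-1}
[\beta^{(i+1)}|b_{t-1}|\cdots|b_{l+1}|a_l|b_{l-1}|\cdots|b_i]v_i
&&(0\leq i<t).
\end{align*}
The image of $q_0^n\otimes v$ under~\eqref{eq:Bar} is~$z_0$. In the
boundary of~$w_i$, the terms containing $a_{l+1}b_l$ and $b_{l+1}a_l$
cancel. The only other non-zero terms come from $\beta a_{t-1}$ and
$a_iv_i$, and these are $z_i$ and $z_{i+1}$. So $z_0$ is homologous
to~$z_t$.
\end{proof}

\begin{thm}\label{thm:LZ}
For $s\geq3$, every element of $D_s$ of positive degree is a boundary in
$\Gamma_*$. Hence $\phi_s$ vanishes on $\Ext_{\A}^{s,s+d}(\F_2,\F_2)$ for
all $s\geq3$ and $d>0$.
\end{thm}
\begin{proof}
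If not, there is a non-zero functional $\phi$ on $D_s$, of some degree
$d>0$, which vanishes on all boundaries lying in~$D_s$. It is then
annihilated. Let $k$ be maximal such that $\phi$ is non-zero on
$q_0^kD_s$, and fix a non-zero $u\in V$.

For $G\in q_0^kD_s$, the reduction of $G/u^k$ modulo~$u$ is $v^2$ for a
unique $v\in q_0^kD_{s-1}$. The map $G\mapsto v$ is onto with kernel
$q_0^{k+1}D_s$, and it takes $\Sq^{2i}G$ to $\Sq^iv$. Therefore $d=2n+k$
for some~$n$, and $y(v)=\phi(G)$ defines a non-zero annihilated functional
of degree~$n$ on $q_0^kD_{s-1}$.

\emph{Suppose that $n+k$ is odd.} As $s-1\geq2$, Theorem~\ref{thm:Key}
gives $v=q_0^kv'$ with $y(v)=1$ such that $\tau_1^{n+k}\otimes v$ is a
boundary in $\Gamma_*\otimes D_{s-1}$. By Proposition~\ref{prop:J},
\[
G=J(\tau_1^{n+k}\otimes v)
 =\sum_{0\neq x\in V}x^k\,v(f_{\langle x\rangle})
 =q_0(V)^k\sum_{0\neq x\in V}v'(f_{\langle x\rangle})
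\]
is a boundary. But Lemma~\ref{lem:Reduction} shows that
$\phi(G)=y(v)=1$, a contradiction.

\emph{Suppose that $n+k$ is even and $k>0$.} A monomial $q^e\in D_s$ of
degree~$d$ with $e_0=k$ corresponds to a monomial of degree~$n$ in which
$q_0$ has exponent $k+e_1$. So $e_1$ is even and
$q^e=\Sq^1(q^eq_1/q_0)$. Hence $\phi$ vanishes on $q_0^kD_s$, again a
contradiction.

\emph{Suppose that $k=0$ and $n$ is even.} Let $t\geq1$ be maximal such
that $\phi$ vanishes on the ideal $(q_0,\ldots,q_{t-1})$. Since $d>0$ we
have $t<s$. Thus $\phi$ factors through reduction modulo a
$t$-dimensional subspace, and there it is non-zero on $v^{2^t}$ for some
$v\in q_0D_{s-t}$. Here $2^{t-1}|v|=n$ is even. By~\eqref{eq:squares} we
have $v^{2^t}=\beta w$ for some~$w$, so $[\beta^{(t)}]v^{2^t}$ is the
boundary of $[\beta^{(t+1)}]w$. Lemma~\ref{lem:Tower} and
Proposition~\ref{prop:J} now show that
\[
G=J(q_0^{|v|}\otimes v)=\sum_{\dim W=t}v(f_W)
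\]
is a boundary, whereas $\phi(G)=1$ by Lemma~\ref{lem:Reduction}.
\end{proof}

There is a Lannes-Zarati homomorphism $\phi_s^K$ for each unstable
module~$K$. Hung \& Tuan~\cite{HungTuan} showed that the image of its dual
is spanned by the classes of the cycles $Gq_0^{|v|}\otimes v$ with
$G\in D_s$ and $v\in K$. The generalised conjecture studied there says
that $\phi_s^K$ always vanishes in positive stems when $s>2$.

\begin{prop}\label{prop:Counterexample}
Let $K\subset H^*(\RP^8)$ be the submodule with basis $x,x^2,x^4,x^8$.
Then $\phi_3^K$ is non-zero in the $8$-stem.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:Tower}, $q_0\otimes x\in\Gamma_3\otimes K$ represents
$[\beta|\beta|\beta]x^8$, which is the image of a non-zero element of
degree~$11$ in $\Tor_3(\F_2\{x^8\})$. The group $\Tor_4(K/\F_2\{x^8\})$
vanishes in degree~$11$, because $\Ext^4_{\A}(\F_2,\F_2)$ is zero in stems
$3$, $5$ and~$6$. So this image is non-zero.
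\end{proof}

\part{Spherical classes}\label{part:3}

\section{The homology of $QS^k$}\label{sec:QS}

Put $X_0=Q_0S^0$ and $X_k=QS^k$ for $k\geq1$. We collect some standard
facts, for which see~\cite[chapter~I]{CLM} and~\cite{Madsen,Mui}.

For a sequence $I$ of length~$r$, let $x_I=\dlQ^I\iota_k\in H_*(X_k)$ if
$k\geq1$, and $x_I=\dlQ^I[1]*[-2^r]$ if $k=0$; in the latter case we
require $r\geq1$. The Pontryagin ring $H_*(X_k)$ is polynomial on the
$x_I$ with $I$ admissible of excess greater than~$k$. Giving $x_I$
\emph{weight} $2^r$ defines a second grading of this ring, which is
preserved by Steenrod operations. The homology suspension
$\sigma\colon\widetilde H_*(X_k)\to H_{*+1}(X_{k+1})$ sends $x_I$
to~$x_I$, and its kernel consists of the decomposables.

For $r\geq1$ let $R_r(k)$ be spanned by the $x_I$ of positive degree with
$I$ admissible of length~$r$ and excess at least~$k$. These $x_I$ are
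exactly the elements of weight~$2^r$ having the form $x_{I'}^{2^i}$, where
$x_{I'}$ is a generator and $i\geq0$. In positive degrees, $R_r(k)$ is
dual to the $\A$-module $\Sigma^kq_0^kD_r$, and its subspace of squares
is the annihilator of $\Sigma^kq_0^{k+1}D_r$. Dualising the
indecomposables therefore gives an embedding of $\A$-modules into the
primitives,
\begin{equation}\label{eq:Primitives}
\Sigma^kq_0^{k+1}D_r\subseteq PH^*(X_k),
\end{equation}
and these classes pair trivially with all weights other than~$2^r$.

For $k\geq1$ the generators are primitive. For $k=0$ the reduced
coproduct of a generator has twice its weight. In either case, the lowest
weight part of a non-zero primitive is primitive for the coproduct which
makes all generators primitive. So it is either $\iota_k$ or an element of
some $R_r(k)$.

By~\cite[section~4]{MM}, a decomposable primitive of $H_*(X_k)$ is a
square, and in odd degrees the primitives map isomorphically onto the
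indecomposables. Spherical classes are primitive and annihilated. Since
$H_*(X_k)$ is polynomial, if $y^2$ is spherical then $y$ is also primitive
and annihilated.

\section{Spherical squares}\label{sec:Squares}

\subsection{Squares of classes of odd degree}\label{subsec:Odd}

Let $E_m$ be the infinite loop space which is the fibre of
$\Sq^{m+1}\colon K(\F_2,m)\to K(\F_2,2m+1)$. It is a classical fact
(see~\cite{BP,Zabrodsky}) that there is a class $\Psi\in H^{2m}(E_m)$
which restricts to the fundamental class of the fibre $K(\F_2,2m)$ and has
coproduct
\begin{equation}\label{eq:Psi}
\mu^*\Psi=\Psi\otimes1+\iota\otimes\iota+1\otimes\Psi,
\end{equation}
where $\iota\in H^m(E_m)$ is the fundamental class. The next argument is
an instance of the method of Zabrodsky~\cite{Zabrodsky} and
Lin~\cite{Lin}.

\begin{lem}\label{lem:Secondary}
Let $X$ be a connected $H$-space of finite type, and let
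$K\subseteq PH^*(X)$ be an $\A$-submodule. Suppose that $v\in K^m$
satisfies $[\Sq^{m+1}]v=0\in\Tor_1(K)$. If $y\in H_m(X)$ is annihilated
and $y^2$ is spherical, then $\langle v,y\rangle=0$.
\end{lem}
\begin{proof}
In the free module $\A\otimes K$ there is an equation
\begin{equation}\label{eq:Syzygy}
\Sq^{m+1}\otimes v=\sum_i\theta_i\rho_i,
\end{equation}
where the $\theta_i\in\bA$ are homogeneous and linearly independent, and
the $\rho_i$ lie in the kernel of $\A\otimes K\to K$. Each $\rho_i$ has
degree at most~$2m$. Comparing components in $\A\otimes K^{2m}$ shows that
$\rho_i\in\A\otimes K^{<2m}$.

Let $B_0$ be the product of the spaces $K(\F_2,|w|)$ as $w$ runs over a
basis of $K^{<2m}$, and let $B_1=\prod_iK(\F_2,|\rho_i|)$. Let $E$ be the
fibre of the infinite loop map $B_0\to B_1$ defined by the~$\rho_i$. Then
\[
\pi_{2m}(E)=0.
\]
Equation~\eqref{eq:Syzygy} gives an infinite loop map $E\to E_m$, whose
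restriction to fibres is $\sum_i\theta_i\colon\Omega B_1\to K(\F_2,2m)$.
We use it to pull $\Psi$ back to~$E$.

The basis defines a map $X\to B_0$, which is an $H$-map because $K$
consists of primitives. It lifts to $g\colon X\to E$, and $g^*\iota=v$. In
the abelian group $[X\times X,E]$ we then have
\[
g\mu=g\,\mathrm{pr}_1+g\,\mathrm{pr}_2+e,
\]
where $e$ factors through $\Omega B_1$. By~\eqref{eq:Psi} there are
classes $e_i\in H^*(X\times X)$ with
\[
\mu^*g^*\Psi=g^*\Psi\otimes1+v\otimes v+1\otimes g^*\Psi+\sum_i\theta_ie_i.
\]
Evaluation on the annihilated class $y\otimes y$ gives
$\langle g^*\Psi,y^2\rangle=\langle v,y\rangle$. But $g_*(y^2)=0$, since
$y^2$ is spherical and $\pi_{2m}(E)=0$.
\end{proof}

\begin{prop}\label{prop:Odd}
Let $y\in H_m(X_k)$ be non-zero, where $k\geq0$ and $m$ is odd. If $y^2$
is spherical, then $y$ has a non-zero part of weight at most~$2$.
\end{prop}
\begin{proof}
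Otherwise the lowest weight part of $y$ lies in $R_r(k)$ for some
$r\geq2$. It is a non-zero annihilated functional of degree $n=m-k$ on
$q_0^kD_r$. By Theorem~\ref{thm:Key}, the submodule
$K=\Sigma^kq_0^{k+1}D_r$ of~\eqref{eq:Primitives} contains a class $v$
with $\langle v,y\rangle=1$ and $[\Sq^{m+1}]v=0$ in $\Tor_1(K)$. This
contradicts Lemma~\ref{lem:Secondary}.
\end{proof}

\subsection{Squares of classes of even degree}\label{subsec:Even}

Restrictions of the following kind have been considered before,
see~\cite{Wellington,Zare}. We give a full proof, in which the case $k=0$
is modelled on Wu's formula for the Pontryagin square of a
Stiefel-Whitney class.

\begin{prop}\label{prop:Even}
Let $y\in H_m(X_k)$ be non-zero, where $k\geq0$ and $m>0$ is even. Then
$y^2$ is not spherical.
\end{prop}
\begin{proof}
Suppose that $y^2=h(f)$. First let $k\geq1$. As $y$ is primitive, it
equals $\sigma y'$ for some $y'\in H_{m-1}(X_{k-1})$, and we can choose
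$y'$ to be primitive since its degree is odd. Both $\dlQ^my'$ and the
Hurewicz image of the adjoint of~$f$ are primitives of odd degree
suspending to~$y^2$, so they are equal. But
$\Sq^1_*\dlQ^my'=\dlQ^{m-1}y'=(y')^2\neq0$, which is impossible for a
spherical class.

Now let $k=0$, and write $y=z^w$ where $z$ is indecomposable of degree~$n$
and $w\geq1$ is a power of~$2$. Let $2^r$ be the largest weight of a
generator occurring linearly in~$z$. The classes in $H^*(B\Sigma_{2^r})$
which vanish on all subgroups $\Sigma_i\times\Sigma_{2^r-i}$ with
$0<i<2^r$ are dual to the generators of weight~$2^r$, and form an
$\A$-module isomorphic to $q_0D_r$. Choose such a class~$b$ pairing
non-trivially with the linear part of $z$ of that weight.
By~\eqref{eq:squares}, $b^2=\Sq^1b'$ for another such class~$b'$. Let
$\tilde b$ be the integral Bockstein of~$b'$.

Take the Evens norms~\cite{Evens} of $1+b\times1$ and $1+\tilde b\times1$
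from $\Sigma_{2^r}\times\Sigma_{L-2^r}$ to~$\Sigma_L$, interpreting them
as $1$ if $L<2^r$. The double coset formula shows that their restrictions
to $\Sigma_{L'}\times\Sigma_{L-L'}$ are the products of the corresponding
norms for the two factors, since subsets of size $2^r$ meeting both
blocks contribute~$1$. By the Barratt-Priddy-Quillen theorem we obtain
classes
\[
v=\sum_{i\geq0}v_i,\quad v_i\in H^{in}(X_0),\qquad
c=\sum_{i\geq0}c_i,\quad c_i\in H^{2in}(X_0;\Z),
\]
with $v_0=c_0=1$, $\mu^*v=v\times v$ and $\mu^*c=c\times c$. The norm is
multiplicative, so $c_i$ reduces to $v_i^2$. The primitive class $v_1$
vanishes on $B\Sigma_L$ for $L<2^r$ and restricts to $b$ on
$B\Sigma_{2^r}$. Hence $\langle v_1,z\rangle=1$, and so
$\langle v_w,y\rangle=1$.

Let $\mathcal P$ be the Pontryagin square. In $H^{2m}(X_0;\Z/4)$ we have
$\mathcal Pv_w-c_w=2\Theta$ for some mod~$2$ class~$\Theta$. Now
$f^*v_w=0$ for degree reasons, and $f^*c_w=0$ because $f$ has finite
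order. Therefore $\langle\Theta,y^2\rangle=0$. As $\Sq^1_*y=0$, there is a
mod~$4$ lift $\tilde y$ of~$y$, and we conclude that
\begin{equation}\label{eq:Pontryagin}
\langle\mathcal Pv_w,\tilde y^2\rangle=\langle c_w,\tilde y^2\rangle\in\Z/4.
\end{equation}
The right hand side is $\langle c,\tilde y\rangle^2$. This is zero,
because $\langle c,\tilde y\rangle$ reduces to $\langle v^2,y\rangle=0$.

For the left hand side, write $\mu^*v_w=v_w\times1+1\times v_w+e$. The
class $e$ is pulled back along $\kappa\times\kappa$, where
\[
\kappa=(v_i)\colon X_0\to\prod_{0<i<w}K(\F_2,in).
\]
As $y$ is primitive and annihilated, $\kappa_*y=0$. So $\kappa_*\tilde y$
is twice a mod~$2$ class and its external square vanishes, giving
$\langle\mathcal Pe,\tilde y\times\tilde y\rangle=0$. Now expand
$\mathcal P(\mu^*v_w)$ using the identity
$\mathcal P(a+a')=\mathcal Pa+\mathcal Pa'+2aa'$, valid in even degrees.
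For degree reasons, the only other term that can contribute on
$\tilde y\times\tilde y$ is $2(v_w\times v_w)$. So the left hand side
of~\eqref{eq:Pontryagin} equals~$2$, a contradiction.
\end{proof}

\section{The Hurewicz image}\label{sec:Hurewicz}

For $f\in\pi_d^s$ with $d>0$, let $f_k\in\pi_{d+k}(X_k)$ be its adjoint,
so $\sigma h(f_k)=h(f_{k+1})$. It is classical that $f$ has Hopf invariant
one if and only if $h(f_d)=\iota_d^2$. This is equivalent to $h(f_0)$
having non-zero weight~$2$ part, namely $x_d=\dlQ^d[1]*[-2]$.

By Browder~\cite{Browder}, $f$ has Kervaire invariant one if and only if
$d=2^{j+1}-2$ and $f$ is detected by $h_j^2$, or equivalently by Adams'
secondary operation $\Phi_{j,j}$. The following criterion is known
(compare~\cite{Eccles}), and we include a proof in the form we need.

\begin{lem}\label{lem:Kervaire}
Let $m=2^j-1$ with $j\geq1$, and let $f\in\pi_{2m}^s$. If $f$ has Kervaire
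invariant one, then $h(f_0)\neq0$. If $h(f_0)=y^2$ where the weight~$2$
part of $y$ is $x_m$, then $f$ has Kervaire invariant one.
\end{lem}
\begin{proof}
Put $N=2^j$. Let $Y$ be the fibre of the map of spectra
$H\Z\to\prod_{i=1}^j\Sigma^{2^i}H\F_2$ given by the $\Sq^{2^i}$. The
relation $\sum_{i=1}^j\Sq^{2N-2^i}\Sq^{2^i}=0$ on integral classes defines
$\Phi_{j,j}\in H^{2N-1}(Y)$, whose fibre we denote by~$Y'$. The unit lifts
to $S^0\to Y'$, and $f$ has Kervaire invariant one exactly when its image
in $\pi_{2m}(Y')=\F_2$ is non-zero.

The connected delooping of $\Omega_0^\infty Y'$ is the fibre of the class
$\sum_i\Sq^{2N-2^i}\iota_{2^i}$ on $\prod_{i=1}^jK(\F_2,2^i)$, and by
instability this class is $\iota_N^2$. So we obtain a loop map
$g\colon X_0\to E_m$, and the Kervaire invariant of $f$ is
$\langle g^*\Psi,h(f_0)\rangle$. This proves the first statement. If
$h(f_0)=y^2$, then by~\eqref{eq:Psi} the invariant is
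$\langle g^*\iota,y\rangle$.

The class $g^*\iota$ is represented by an infinite loop map
$X_0\to K(\F_2,m)$. It therefore vanishes on decomposables, and on
generators of weight greater than~$2$, since modulo decomposables these
are Dyer-Lashof operations on classes of smaller positive degree. Its
restriction to $B\Sigma_2$ is the functional operation $\Sq^N$ of the
Kahn-Priddy map $\Sigma^\infty\RP^\infty\to S^0$, which is
non-zero~\cite{KP}. So $\langle g^*\iota,x_m\rangle=1$.
\end{proof}

\begin{thm}\label{thm:Curtis}
Let $f\in\pi_d^s$ with $d>0$. Its Hurewicz image in $H_d(Q_0S^0;\F_2)$ is
non-zero if and only if $f$ has Hopf invariant one or Kervaire invariant
one. For $k\geq1$, its Hurewicz image in $H_{d+k}(QS^k;\F_2)$ is non-zero
if and only if $f$ has Hopf invariant one and $k\leq d$.
\end{thm}
\begin{proof}
We have seen that these conditions are sufficient, and $H_{d+k}(X_k)=0$
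for $k>d$. So suppose that $h(f_0)\neq0$ and that $f$ does not have Hopf
invariant one. We must show that $h(f_1)=0$ and that $f$ has Kervaire
invariant one.

Let $k$ be maximal with $h(f_k)\neq0$. Then $h(f_k)$ is a decomposable
primitive, so it is a square~$y^2$. By Proposition~\ref{prop:Even} the
degree of $y$ is odd, and by Proposition~\ref{prop:Odd}, $h(f_k)$ has a
non-zero part of weight at most~$4$. Suspension preserves weight, so the
same holds for $h(f_0)$.

All weights in $H_*(X_0)$ are even, and $h(f_0)$ has no part of
weight~$2$. Its lowest weight part is therefore a non-zero annihilated
element of $R_2(0)$. By Lemma~\ref{lem:Rank2}, we have $d=2m$ with
$m=2^j-1$, and this element vanishes on $q_0D_2$. So it is a square,
necessarily $x_m^2$. As $\sigma(x_m^2)=0$, we must have $k=0$. The
weight~$2$ part of $y$ is then $x_m$, and Lemma~\ref{lem:Kervaire}
applies.
\end{proof}

Combining this with the solutions of the Hopf and Kervaire invariant
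problems (see \cite{Adams,HHR,LWX} and the references there) determines
the image completely.

\begin{cor}\label{cor:Image}
For $d>0$, the image of $\pi_d^s\to H_d(Q_0S^0;\F_2)$ has order~$2$ if
\[
d\in\{1,2,3,6,7,14,30,62,126\},
\]
and is zero otherwise.
\end{cor}

\end{document}
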